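\documentclass[leqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\CZ}{\mathcal Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\CX}{\mathcal X}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\IW}{{}^IW}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Tr}{Tr}
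\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\let\phi\varphi
\let\epsilon\varepsilon

\begin{document}

\title{Intersection cohomology of zip strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An algebraic zip datum on a reductive group $G$ defines a stratification of $G$, which specializes to the Ekedahl--Oort stratification and to Lusztig's $G$-stable pieces. Pink, Wedhorn and Ziegler determined the closures of the strata. We develop the Kazhdan--Lusztig theory of these closures. For every connected zip datum we prove that the intersection complex of a closure, and more generally every character sheaf, restricts on each stratum to a direct sum of shifted character sheaves of a Levi subgroup. For zip data of Frobenius type we compute all stalks of the intersection complexes of the closures, as graded representations of finite reductive groups, from a canonical basis attached to the Hecke algebra.

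This gives the local intersection cohomology of all closed Ekedahl--Oort strata, in every codimension and in every characteristic $p$. We also prove the semisimplicity statement for character sheaves on the wonderful compactification, along its whole boundary.
\end{abstract}


\section{Introduction}

\subsection{Background}

Pink, Wedhorn and Ziegler \cite{PWZ1} attach to an algebraic zip datum $\CZ=(G,P,Q,\phi)$ a decomposition of $G$ into smooth strata $G^w$, and they show that the closure relation is a twisted Bruhat order. If $P$ and $Q$ are Borel subgroups, the strata are Bruhat cells, and the singularities of their closures are described by the polynomials of Kazhdan and Lusztig \cite{KL1}, \cite{KL2}. It is natural to ask for such a description for all zip data. The question arises in both of the situations that motivated \cite{PWZ1}.

If $\phi$ is a Frobenius isogeny, the strata are the local models of the Ekedahl--Oort strata of Shimura varieties. Their closures behave quite differently from Schubert varieties. Already for abelian threefolds one meets $p^3+1$ branches through a point, and cones over Fermat curves. Koskivirta \cite{Kos} studied the normalizations of the closures. Koskivirta, La Porta and Reppen \cite{KLR} gave criteria for normality and smoothness of certain unions of strata, and Koskivirta and La Porta \cite{KLa} recently gave an algorithm that detects singularities in codimension one. Lang \cite{Lang} explained how to approach simple perverse sheaves on the stack of $G$-zips and computed several examples. To our knowledge, neither pointwise purity nor a general formula for the stalks was known.

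If $\phi$ is an isomorphism, the strata include the $G$-stable pieces on which Lusztig \cite{Lu2} built his theory of parabolic character sheaves and of character sheaves on the wonderful compactification $\bar G$. By work of Lusztig and He \cite{He1}, the perverse constituents of the restriction of such a sheaf to a piece are again character sheaves. He \cite{He3} showed that the restrictions are semisimple on the pieces inside the semistable locus of $\bar G$.

We treat both situations by one argument.

\subsection{Main results}\label{Main}

Let $k$ be an algebraic closure of $\BF_p$ and $\CZ=(G,P,Q,\phi)$ a connected algebraic zip datum over $k$. We choose a frame $(B,T,g)$ in the sense of \cite{PWZ1} and translate by $g^{-1}$, so that $g=1$. Then $P=LU$ and $Q=MV$ are standard parabolics of types $I$ and $J$, and $\phi\colon L\to M$ is an isogeny with $\phi(T)=T$ and $\phi(B\cap L)=B\cap M$. It induces an isomorphism $\psi\colon(W_I,I)\to(W_J,J)$ between parabolic subgroups of the Weyl group $(W,S)$. The zip group $E\subset P\times Q$ consists of the pairs whose Levi components have the form $(l,\phi(l))$, and it acts on $G$ by left and right translation.

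The strata are indexed by the set $\IW$ of minimal representatives for $W_I\backslash W$. For $w\in\IW$ let $K_w$ be the largest subset of $w^{-1}Iw$ that is mapped onto itself by $\psi_w\colon u\mapsto\psi(wuw^{-1})$. It is contained in $J$. The standard Levi subgroup $H_w$ of type $K_w$ carries the isogeny $\phi_w(h):=\phi(\dot wh\dot w^{-1})$, and $G^w$ is the union of the $E$-orbits that meet the image of
$$j_w\colon H_w\to G,\qquad h\mapsto\dot wh.$$
So an equivariant complex on $G$ has all its stalks among those of its pullbacks under the $j_w$. Put $\CZ_w:=(H_w,H_w,H_w,\phi_w)$.

In Definition \ref{CharDef} we define character sheaves for any zip datum, following Lusztig. They include the intersection complexes of all the closures $\overline{G^w}$. Our first result is:

\begin{theorem}\label{ThmA}
Let $C$ be a character sheaf for $\CZ$. For every $w\in\IW$, the complex $j_w^*C$ is a direct sum of shifts of character sheaves for $\CZ_w$.
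\end{theorem}

We say that $\CZ$ is \emph{of Frobenius type} if $\phi$ is the restriction of the Frobenius endomorphism of an $\BF_q$-structure on $G$. Then each $G^w$ is one orbit, and the component group of the stabilizer of $\dot w$ is the finite reductive group $\Gamma_w$ of fixed points of $\phi_w$. Thus the simple equivariant perverse sheaves on $G$ are shifts of the intersection complexes $\IC(w,\rho)$ of the pairs consisting of an element $w\in\IW$ and an irreducible representation $\rho$ of $\Gamma_w$. We normalize $\IC(w,\rho)$ so that its restriction to $G^w$ sits in degree $0$.

\begin{theorem}\label{ThmB}
If $\CZ$ is of Frobenius type, every $\IC(w,\rho)$ is pointwise pure.
\end{theorem}

To compute the stalks, let $\bH$ be the Hecke algebra of $W$ over $\BQ[v^{\pm1}]$, with standard basis $(T_x)$ and bar involution $h\mapsto\bar h$. Write $[T_x]h$ for the coefficient of $T_x$ in $h$. For $w\in\IW$ and $K=K_w$, let $Y_w$ be the set of $y\in W_I$ of minimal length in $(wW_Kw^{-1})y$. We define a linear map from $\bH$ to the Hecke algebra $\bH_K$ of $W_K$ by
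\begin{equation}\label{ResDef}
\res_w(h):=\sum_{y\in Y_w}\ \sum_{u\in W_K}\ [T_{y^{-1}wu}]\bigl(h\,T_{\psi(y)^{-1}}\bigr)\cdot T_u .
\end{equation}
Let $\CC_w$ be the space of $\BQ$-valued functions on $W_K$ that are constant on $\psi_w$-conjugacy classes. The character table of $\bH_K$ gives a map $c_w\colon\bH_K\to\CC_w[v^{\pm1}]$, and Deligne--Lusztig theory attaches to each $f\in\CC_w$ a rational virtual character $R_w(f)$ of $\Gamma_w$. Both are recalled in Subsection \ref{Hecke}. Put
$$\bM:=\bigoplus_{w\in\IW}\CC_w[v^{\pm1}],\qquad
\tau\colon\bH\to\bM,\quad h\mapsto\bigl(v^{\ell(w)}c_w(\res_w(h))\bigr)_w .$$
The module $\bM$ and the map $\tau$ depend only on $(W,S,I,\psi)$.

\begin{theorem}\label{ThmC}
Assume that $\CZ$ is of Frobenius type.
\begin{itemize}
\item[(a)] There is a unique involution $m\mapsto\bar m$ of $\bM\otimes\BQ(v)$, semilinear for $v\mapsto v^{-1}$, such that $\overline{\tau(h)}=\tau(\bar h)$ for all $h\in\bH$.
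\item[(b)] For $w\in\IW$ and $f\in\CC_w$ there is a unique element $C_{w,f}\in\bM$ which is fixed by this involution, has component $f$ at $w$, and has component in $v^{-1}\CC_{w'}[v^{-1}]$ at every $w'\neq w$.
\item[(c)] For all $w,w'\in\IW$ we have the following equality of graded virtual characters of $\Gamma_{w'}$:
$$\sum_i(-v)^i\,\bigl[\CH^i\bigl(\IC(\overline{G^w})\bigr)_{\dot w'}\bigr]\ =\ v^{\ell(w)-\ell(w')}\,R_{w'}\bigl((C_{w,1})_{w'}\bigr).$$
More generally, the same formula holds with $C_{w,f}$ on the right and the linear combination $\sum_\rho\langle R_w(f),\rho\rangle\IC(w,\rho)$ on the left.
\end{itemize}
\end{theorem}

Since $v$ records the cohomological degree, (c) determines each cohomology group of each stalk. For $I=\varnothing$ it is the theorem of Kazhdan and Lusztig. If all simple factors of $L$ are of type $A$, the $R_w(f)$ span the space of unipotent characters, so (c) covers all unipotent $\rho$. For the remaining local systems, and for other isogenies, we prove Theorems \ref{ThmA} and \ref{ThmB} but no formula of this kind.

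\subsection{Applications}

Let $\mathcal S$ be the special fiber of a Shimura variety of Hodge type with hyperspecial level at $p$. By Zhang \cite{Zh} it has a smooth morphism to the stack of $G$-zips, which by \cite{PWZ2} is $[E\backslash G]$ for a zip datum of Frobenius type. The Ekedahl--Oort strata are the preimages of the orbits. Intersection complexes commute with smooth pullback, so Theorem \ref{ThmC} computes the local intersection cohomology of every closed Ekedahl--Oort stratum at each of its points. In particular the local Betti numbers, among them the number of branches, are given by explicit polynomials in $p$ (Corollary \ref{Betti}). We list the result for abelian threefolds in Example \ref{Threefolds}.

For the zip data that correspond to Lusztig's varieties (see \cite{PWZ1}, Section 12), Theorem \ref{ThmA}says that parabolic character sheaves have semisimple restriction to every $G$-stable piece. The method also allows one to pass from one $G\times G$-orbit of $\bar G$ to another. We prove the following, whose precise form is Theorem \ref{Wonderful}.

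\begin{theorem}\label{ThmD}
Let $G$ be semisimple and adjoint. Every character sheaf on the wonderful compactification $\bar G$ restricts, on every $G$-stable piece, to a direct sum of shifts of character sheaves.
\end{theorem}

\subsection{Contents of the paper}

Section \ref{Prelim} fixes notation and states the results that we quote. In Section \ref{Straight} we show that a twisted action of a unipotent group can be straightened to a translation action. In Section \ref{Restrict} we use this to write the restriction of a character sheaf to a stratum in terms of hyperbolic localizations, and we deduce Theorems \ref{ThmA} and \ref{ThmB}. The tori that we use for this lie in $T\times T$ and need not lie in the zip group. Theorem \ref{ThmC} is proved in Section \ref{Canonical} and illustrated in Section \ref{Examples}. Section \ref{Compact} treats $\bar G$.

Several ideas come from earlier work. The chain of subsets in Lemma \ref{Chain} is of the kind introduced by B\'edard and used in \cite{Lu2} and \cite{PWZ1}. Hyperbolic localization is due to Braden \cite{Bra}. Positivity properties of products $T_yC'_x$ go back to Dyer and Lehrer \cite{DyL}, and the use of hyperbolic localization to pass to parabolic subalgebras goes back to Grojnowski and Haiman \cite{GH}. Partial conjugation in Coxeter groups was studied by He \cite{He2}; for the associated class polynomials see also \cite{HS}. Theorem \ref{ThmC} (b) is modeled on the characterization of the basis in \cite{KL1}.


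\section{Preliminaries}\label{Prelim}

\subsection{Zip data}

We keep the notation of Subsection \ref{Main}. For $X\subset S$ we write $P_X=L_XU_X$ for the standard parabolic of type $X$ with its Levi decomposition, and $\Phi_X$ for the root system of $L_X$. The roots of $B$ are the positive ones. For a standard Levi subgroup $L'$ we put $B_{L'}:=B\cap L'$. The isogeny $\phi$ permutes root subgroups. This defines a bijection $\Phi_I\to\Phi_J$, again called $\psi$, which respects positivity and supports.

We regard $L$ as a subgroup of $E$ through $l\mapsto(l,\phi(l))$, and $U$ and $V$ as the subgroups $U\times1$ and $1\times V$. The action of $e\in E$ on $x\in G$ is written $e\cdot x$.

We use the following facts from \cite{PWZ1}, Theorems 5.10, 5.11, 5.14 and 6.2. The $G^w$ form a partition of $G$ into smooth subvarieties of dimension $\dim P+\ell(w)$. Each $G^w$ equals both $E\cdot\dot wH_w$ and $E\cdot B\dot wB$, and its closure is a union of strata. We order $\IW$ by inclusion of closures. The assertions on orbits and stabilizers in the Frobenius case are Theorems 7.5 and 8.1 there.

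\subsection{Sheaves}

By a complex we mean an object of the bounded constructible derived category of $\bar\BQ_\ell$-sheaves, where $\ell\ne p$. Statements about weights refer to models over a sufficiently large finite field. Direct sum decompositions are always taken over $k$. We use weights, the decomposition theorem and the relative hard Lefschetz theorem as in \cite{BBD}, Chapter 5.

\begin{lemma}\label{Split}
Let $C$ be a successive extension of complexes $C_1,\dots,C_r$ that are pure of the same weight. Then $C$ is pure of that weight, and $C\cong\bigoplus_iC_i$.
\end{lemma}

\begin{proof}
Purity is stable under extensions, and we may assume $r=2$. The connecting maps in the long exact sequence of perverse cohomology join perverse sheaves of different weights, so they vanish. Over $k$, pure perverse sheaves are semisimple and a pure complex is the sum of its shifted perverse cohomology sheaves (\cite{BBD}, 5.3.8 and 5.4.5).
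\end{proof}

\begin{theorem}[Braden \cite{Bra}, Theorems 1 and 8]\label{Braden}
Let $\BG_m$ act on a normal variety $X$, let $F$ be a connected component of the fixed locus, and let $X^+$ be the set of points whose limit for $t\to0$ lies in $F$. Let $i\colon X^+\to X$ be the inclusion and $\pi\colon X^+\to F$ the limit map. If $A$ is a $\BG_m$-equivariant pure complex on $X$, then $\pi_!i^*A$ is pure of the same weight.
\end{theorem}

Let $B'=U'\rtimes T'$ be a connected solvable group. For $n$ prime to $p$ it has a connected covering, obtained by pulling back along the $n$-th power map of $T'$. A complex on a $B'$-variety is called \emph{monodromic} if it is equivariant under one of these coverings. Equivariance under a connected group is inherited by perverse cohomology sheaves and by their simple constituents, so the same is true for being monodromic.

\subsection{Hecke algebras and Deligne--Lusztig varieties}\label{Hecke}

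The algebra $\bH$ is normalized by $(T_s+1)(T_s-v^2)=0$. Let $C'_x=v^{-\ell(x)}\sum_{x'}P_{x',x}(v^2)T_{x'}$ be the Kazhdan--Lusztig basis, which is fixed by the bar involution, and put $h_x:=v^{\ell(x)}C'_x$. Let $A_x$ be the intersection complex of $\overline{B\dot xB}$, beginning in degree $0$ and pure of weight $0$. Over a large field with $q'$ elements, we identify the specialization of $\bH$ at $v^2=q'$ with the convolution algebra of $B$-biinvariant functions. Then $h_x$ is the trace function of $A_x$ by \cite{KL2}.

Now fix $w\in\IW$ and put $K=K_w$. Form the semidirect product of $W_K$ with a cyclic group whose generator $\gamma$ acts by $\psi_w$. Every $\psi_w$-stable irreducible representation $\mathcal E$ of $W_K$ extends to it over $\BQ$, uniquely up to the sign of $\gamma$. The functions $\chi_{\mathcal E}(u):=\Tr(u\gamma,\mathcal E)$ form a basis of $\CC_w$. If $\mathcal E_v$ denotes the corresponding module of the extended Hecke algebra over $\BQ(v)$, we set
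$$c_w(a):=\sum_{\mathcal E}\Tr(a\gamma,\mathcal E_v)\,\chi_{\mathcal E}\qquad(a\in\bH_K).$$
At $v=1$, the function $c_w(T_u)$ is a nonzero multiple of the characteristic function of the $\psi_w$-conjugacy class of $u$.

Suppose that $\CZ$ is of Frobenius type. Then $\phi_w$ is a Frobenius endomorphism of $H_w$ that preserves $B_{H_w}$ and $T$. For $u\in W_K$ let $X(u)$ be the Deligne--Lusztig variety of all $hB_{H_w}$ with $h^{-1}\phi_w(h)\in B_{H_w}\dot uB_{H_w}$. Define
$$R_w(f):=\frac1{\#W_K}\sum_{u\in W_K}f(u)\sum_i(-1)^i\,[H^i_c(X(u))].$$
By \cite{DL}, the map $R_w$ is an isometry from $\CC_w$ into the space of rational virtual characters of $\Gamma_w$, and $R_w(1)$ is the trivial character.

\begin{theorem}[Lusztig \cite{Lu1}, Theorem 3.8]\label{Lusztig}
For every $u\in W_K$ we have
$$\sum_i(-v)^i\,\bigl[I\!H^i\bigl(\overline{X(u)}\bigr)\bigr]=R_w(c_w(h_u)).$$
\end{theorem}


\section{Straightening the twisted action}\label{Straight}

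In this section and the next we fix $w\in\IW$ and abbreviate
$$K:=K_w,\qquad K':=wKw^{-1}\subset I,\qquad H:=L_K=H_w,\qquad H':=L_{K'},\qquad N:=U_{K'}\cap L .$$
Then $\phi(H')=H$, and $\phi$ maps $N$ bijectively onto $U_K\cap M$. The minimality of $w$ means that $w^{-1}\Phi_I^+\subset\Phi^+$. Therefore
\begin{equation}\label{Positive}
\dot w^{-1}B_{H'}\dot w=B_H\qquad\text{and}\qquad\dot w^{-1}N\dot w\subset U_K .
\end{equation}

\begin{lemma}\label{Chain}
There are subsets $J=J_0\supset J_1\supset\cdots$, equal to $K$ from some point on, such that a root $\beta\in\Phi_J$ lies in $\Phi_{J_{m+1}}$ if and only if $w^{-1}\psi^{-1}(\beta)\in\Phi_{J_m}$.
\end{lemma}

\begin{proof}
Write $\vartheta:=w^{-1}\psi^{-1}$. Define $J_{m+1}$ as the set of $s\in J$ whose simple root $\alpha_s$ satisfies $\vartheta(\alpha_s)\in\Phi_{J_m}$. For $\beta\in\Phi_J^+$, the root $\vartheta(\beta)$ is a combination with positive coefficients of the positive roots $\vartheta(\alpha_s)$, where $s$ runs through the support of $\beta$. This gives the stated equivalence.

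By induction the $J_m$ decrease and contain $K$. Let $J_\infty$ be their eventual value. The injection $\vartheta$ maps $\Phi^+_{J_\infty}$ into itself, hence onto itself. So $w^{-1}$ maps the positive roots of type $\psi^{-1}(J_\infty)$ onto those of type $J_\infty$, and therefore simple roots to simple roots. Thus $J_\infty\subset w^{-1}Iw$ and $\psi_w(J_\infty)=J_\infty$, which forces $J_\infty\subset K$.
\end{proof}

\begin{corollary}\label{Triples}
Every element of $W$ can be written in exactly one way as $y^{-1}wu\,\psi(y)$ with $w\in\IW$, $y\in Y_w$ and $u\in W_{K_w}$.
\end{corollary}

\begin{proof}
Let $E_w$ be the largest subgroup of $w^{-1}W_Iw$ that is mapped onto itself by $\psi_w$. By \cite{PWZ1}, Theorem 9.11 (see also \cite{He2}, Corollary 2.6), every element of $W$ has the form $y^{-1}wu\,\psi(y)$ with $w\in\IW$, $y\in W_I$ and $u\in E_w$.

We claim that $E_w=W_K$. Clearly $W_K\subset E_w\subset W_{J_0}$. If $E_w\subset W_{J_m}$, then $wE_ww^{-1}$ lies in $W_I\cap wW_{J_m}w^{-1}$. This intersection of parabolic subgroups is generated by the reflections that it contains, so it equals $\psi^{-1}(W_{J_{m+1}})$ by Lemma \ref{Chain}. Hence $E_w\subset W_{J_{m+1}}$, and the claim follows.

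A left factor of $y$ that lies in $W_{K'}$ can be absorbed into $u$, so we may take $y\in Y_w$. The number of triples $(w,y,u)$ is $\#\IW\cdot\#W_I=\#W$, which gives uniqueness.
\end{proof}

Let $D:=NV\subset E$. This connected unipotent group is normalized by $H'$ and has the same dimension as $U_K$. By \eqref{Positive} it preserves the coset $\dot whU_K$ for every $h\in H$.

\begin{proposition}\label{Straighten}
The morphism $\alpha\colon D\times H\to\dot wP_K$, $(d,h)\mapsto d\cdot\dot wh$, is a universal homeomorphism. It commutes with the projections of both sides to $H$.
\end{proposition}

\begin{proof}
We first show that the stabilizer of $\dot wh$ in $D(k)$ is trivial. An element $(n,\phi(n)z)$ with $n\in N$ and $z\in V$ lies in this stabilizer if and only if
\begin{equation}\label{Stab}
\dot w^{-1}n\dot w=h\,\phi(n)z\,h^{-1}.
\end{equation}
The groups $V=U_{J_0}\subset U_{J_1}\subset\cdots\subset U_K$ are normalized by $H$. Suppose that $\phi(n)\in U_{J_{m+1}}$. Then $n$ is a product of elements of the root subgroups for $\psi^{-1}(\beta)$ with $\beta\in\Phi_J^+\smallsetminus\Phi_{J_{m+1}}$. By Lemma \ref{Chain} we have $\dot w^{-1}n\dot w\in U_{J_m}$, and \eqref{Stab} gives $\phi(n)\in U_{J_m}$. As $\phi(n)\in U_K$, descending induction yields $\phi(n)\in V\cap M=1$. Hence $n=1$ and $z=1$.

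So the $D$-orbit of $\dot wh$ has the same dimension as $\dot whU_K$. Orbits of unipotent groups on affine varieties are closed, so the orbit is all of $\dot whU_K$. Thus $\alpha$ is a bijective morphism between smooth irreducible varieties, and the extension of function fields is purely inseparable. By Zariski's main theorem, $D\times H$ is open in the normalization of $\dot wP_K$ in this extension. That normalization is finite and radicial over $\dot wP_K$, so by surjectivity it equals $D\times H$.
\end{proof}


\section{Restriction to a stratum}\label{Restrict}

\subsection{Character sheaves}

Let $\CX:=LV/B_L$, where $LV$ is formed inside $E$. If $A$ is a $B_L$-equivariant complex on $G$, its pullback under $LV\times G\to G$, $(e,x)\mapsto e^{-1}\cdot x$, descends to a complex $\tilde A$ on $\CX\times G$. With $\pr$ the projection to $G$, we put
$$\av(A):=\pr_!\tilde A\,[2\dim V](\dim V).$$
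We write $\av_w$ for the corresponding functor for $\CZ_w$, which is formed using the projective variety $H/B_H$.

\begin{definition}\label{CharDef}
A $B_L$-equivariant complex on $G$ is called \emph{admissible} if it is monodromic for the action of $B_L\times B_M$ by left and right translation. A \emph{Schubert sheaf} is a simple $B_L$-equivariant perverse sheaf on $G$ that is monodromic for $B\times B$. A \emph{character sheaf} for $\CZ$ is a simple perverse sheaf, some shift of which is a direct summand of $\av(A)$ for a Schubert sheaf $A$.
\end{definition}

A Schubert sheaf is the intersection complex of a rank one local system of finite order on a Bruhat cell. So it is pure, and it is equivariant under $B_LUV$. Therefore $\tilde A$ comes from the projective variety $E/B_LUV=L/B_L$, times $G$, and $\av(A)$ is the direct image from there, with no shift. In particular $\av(A)$ is pure and $E$-equivariant. The more general admissible complexes will be needed in Section \ref{Compact}.

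\begin{construction}\label{Hyp}
Let $i\colon P_K\to G$ be the map $x\mapsto\dot wx$ and let $\pi\colon P_K\to H$ be the projection. For $y\in Y_w$ and an admissible complex $A$, let $A^y$ be the pullback of $A$ under $x\mapsto\dot y^{-1}x\,\phi(\dot y)$. Put
$$r_y(A):=\pi_!\,i^*A^y\,[2n_y](n_y),\qquad\text{where }n_y:=\dim U_K-\ell(y).$$
The minimality of $y$ gives $\dot y^{-1}B_{H'}\dot y\subset B_L$. So $A^y$ is equivariant under $B_{H'}$ and monodromic for $B_{H'}\times B_H$. By \eqref{Positive}, the complex $r_y(A)$ is then admissible for $\CZ_w$.
\end{construction}

\begin{lemma}\label{HypPure}
If $A$ is admissible and pure, then $r_y(A)$ is pure of the same weight.
\end{lemma}

\begin{proof}
Choose a dominant cocharacter $\delta$ of $T$ with centralizer $H$. Let $t\in\BG_m$ act on $G$ by $\dot wx\mapsto\dot w\,\delta(t)x\delta(t)^{-1}$. This action factors through $T\times T$, so after replacing $\delta$ by a multiple, $A^y$ is equivariant. The fixed locus is $\dot wH$ and its attracting set is $\dot wP_K$. Now apply Theorem \ref{Braden}, and note that $[2n_y](n_y)$ does not change weights.
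\end{proof}

\subsection{The restriction formula}

\begin{theorem}\label{Mackey}
Let $A$ be admissible and pure. Then $j_w^*\av(A)$ is pure of the same weight, and
$$j_w^*\av(A)\ \cong\ \bigoplus_{y\in Y_w}\av_w\bigl(r_y(A)\bigr)\ \cong\ \bigoplus_{y\in Y_w}\bigoplus_{m}\av_w\bigl(\pH^m(r_y(A))\bigr)[-m].$$
In particular $j_w^*\av(A)$ is a direct sum of shifts of character sheaves for $\CZ_w$.
\end{theorem}

\begin{proof}
The Bruhat decomposition of $L$ shows that $\CX$ is the disjoint union of the locally closed orbits
$$\CX_y:=H'D\,\dot yB_L/B_L\qquad(y\in Y_w).$$
By base change, $j_w^*\av(A)$ is a successive extension of complexes $C_y$, where $C_y$ is obtained by replacing $\CX$ with $\CX_y$ in the definition of $\av$. We claim that $C_y\cong\av_w(r_y(A))$.

The stabilizer of $\dot yB_L$ in $H'D$ is $B_{H'}N_y$, where $N_y:=N\cap\dot yB\dot y^{-1}$ has dimension $\dim N-\ell(y)$. Hence $\CX':=H'D/B_{H'}\to\CX_y$ is a fibration in affine spaces of this dimension. Let $C'$ be the complex on $\CX'\times H$ obtained by descending the pullback of $A^y$ under $(e,h)\mapsto e^{-1}\cdot\dot wh$. It is the pullback of $\tilde A$ to $\CX'\times H$. Since $\dim N_y+\dim V=n_y$, we find that $C_y$ is the direct image with compact supports of $C'[2n_y](n_y)$ along $\CX'\times H\to H$.

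We compute this direct image in two steps, passing through $(H'/B_{H'})\times H$. Write $e=h'd^{-1}$ with $h'\in H'$ and $d\in D$, and put $h_1:=\dot w^{-1}h'\dot w\in H$. Then
$$e^{-1}\cdot\dot wh\ =\ \alpha\bigl(d,\ h_1^{-1}h\,\phi_w(h_1)\bigr).$$
So the direct image of $C'$ on $(H'/B_{H'})\times H$ is the descent of the pullback of $(\pr_H)_!\,\alpha^*A^y$ under $(h',h)\mapsto h_1^{-1}h\,\phi_w(h_1)$. By Proposition \ref{Straighten} we have $(\pr_H)_!\,\alpha^*A^y=\pi_!i^*A^y$. This identification is equivariant, because $\alpha$ is equivariant for $B_{H'}\cong B_H$ acting on $D$ by conjugation and on $H$ by twisted conjugation. Taking the direct image along $H'/B_{H'}\cong H/B_H$ now gives the claim.

The functor $\av_w$ is a smooth pullback followed by a proper direct image, so it preserves purity. By Lemma \ref{HypPure} all the $C_y$ are pure of the same weight as $A$. Lemma \ref{Split} gives the purity of $j_w^*\av(A)$ and the first isomorphism. Applying the same lemma to the image under $\av_w$ of the perverse filtration of $r_y(A)$ gives the second isomorphism. Finally each $\pH^m(r_y(A))$ is semisimple, $B_H$-equivariant and monodromic for $B_H\times B_H$. So it is a direct sum of Schubert sheaves for $\CZ_w$.
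\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
A shift of $C$ is a direct summand of $\av(A)$ for a Schubert sheaf $A$. So a shift of $j_w^*C$ is a direct summand of $j_w^*\av(A)$, and Theorem \ref{Mackey} applies.
\end{proof}

\begin{proposition}\label{AreChar}
\begin{itemize}
\item[(a)] The complex $\IC(\overline{G^w})$ is a direct summand of $\av(A_w)$.
\item[(b)] If $\CZ$ is of Frobenius type, every $\IC(w,\rho)$ is a shift of a character sheaf.
\end{itemize}
\end{proposition}

\begin{proof}
The complex $\av(A_w)$ is the direct image of the intersection complex of the irreducible variety $E\times^{B_LUV}\overline{B\dot wB}$ under a proper surjection onto $\overline{G^w}$. Over a dense open subset, its cohomology sheaf in degree $0$ is a local system that contains the constant sheaf. The decomposition theorem gives (a).

For (b), by \cite{DL}, Corollary 7.7, the representation $\rho$ occurs in the cohomology with compact supports of some $X(u)$ with coefficients in one of the rank one local systems defined there. This cohomology is the stalk at $1$ of $\av_w$ applied to the extension by zero of a monodromic local system on $B_H\dot uB_H$. That extension by zero is a successive extension of shifts of Schubert sheaves. Hence $\rho$ occurs in the stalk of $\av_w(A')$ for some Schubert sheaf $A'$ on $H$.

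By \eqref{Positive} we have $P_{K'}\dot wP_K=U\dot wP_K$, and by Proposition \ref{Straighten} this double coset lies in $G^w$. It projects smoothly onto $H$, with affine spaces as fibers. Let $A$ be the intermediate extension to $G$ of the perverse pullback of $A'$. It is a Schubert sheaf, and $r_1(A)$ is a shift of $A'$. The complex $\av(A)$ is supported on $\overline{G^w}$, and by Theorem \ref{Mackey} its stalk at $\dot w$ contains $\rho$. By the decomposition theorem it has a shift of $\IC(w,\rho)$ as a direct summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $A$ be a Schubert sheaf. By Lang's theorem $H$ acts transitively on itself by twisted conjugation, so $j_w^*\av(A)$ has lisse cohomology sheaves. It is pure by Theorem \ref{Mackey}, and $H$ is smooth, so it is pointwise pure. As this holds for all $w$, the equivariant complex $\av(A)$ is pointwise pure.

By Proposition \ref{AreChar}, over a large finite field any $\IC(w,\rho)$ has a model which is, up to shift, a subquotient of a perverse cohomology sheaf of such a complex $\av(A)$. The corresponding filtration of $\av(A)$ splits over $k$. So the stalks of the model are subquotients of those of $\av(A)$, compatibly with Frobenius.
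\end{proof}


\section{The canonical basis}\label{Canonical}

Throughout this section and the next, $\CZ$ is of Frobenius type.

\subsection{Stalks of the averaged Schubert sheaves}

\begin{proposition}\label{Stalks}
For all $x\in W$ and $w\in\IW$ we have
$$\sum_i(-v)^i\,\bigl[\CH^i(\av(A_x))_{\dot w}\bigr]\ =\ R_w\bigl(c_w(\res_w(h_x))\bigr).$$
\end{proposition}

\begin{proof}
We use the notation of Section \ref{Straight}. Fix $y\in Y_w$, and work over a large field with $q'$ elements. The element $\psi(y)$ has minimal length in $W_K\psi(y)$. So the orbit map $U_K\to B\phi(\dot y)B/B$ is surjective, with $q'^{\,n_y}$ rational points in each fiber. Therefore the value of the trace function of $r_y(A_x)$ at $h\in H$ is
$$q'^{\,-n_y}\sum_{z\in U_K}h_x\bigl(\dot y^{-1}\dot wh\,z\,\phi(\dot y)\bigr)\ =\ \bigl(h_x\,T_{\psi(y)^{-1}}\bigr)\bigl(\dot y^{-1}\dot wh\bigr).$$
If $h\in B_H\dot uB_H$, then $\dot y^{-1}\dot wh$ lies in the Bruhat cell of $y^{-1}wu$, because $y^{-1}w\Phi_K^+\subset\Phi^+$. So this trace function is the specialization at $v^2=q'$ of
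$$a_y:=\sum_{u\in W_K}[T_{y^{-1}wu}]\bigl(h_x\,T_{\psi(y)^{-1}}\bigr)\cdot T_u\ \in\ \bH_K .$$

On the other hand, $r_y(A_x)$ is $B_H\times B_H$-equivariant, and it is pure of weight $0$ by Lemma \ref{HypPure}. Let $A^H_u$ denote the analogue of $A_u$ for $H$. Then $r_y(A_x)$ is a direct sum of complexes $A^H_u[-m]$, with multiplicities $\mu_{y,u,m}$ say, and the Frobenius eigenvalues belonging to $A^H_u[-m]$ have weight $m$. Comparing trace functions over all finite extensions and separating weights, we obtain
$$a_y=\sum_{u,m}\mu_{y,u,m}\,(-v)^m\,h_u .$$

By Theorem \ref{Mackey}, the complex $j_w^*\av(A_x)$ is the direct sum of the $\av_w(A^H_u)[-m]$ with multiplicities $\sum_y\mu_{y,u,m}$. The cohomology sheaves on both sides are equivariant under the connected group $H$, so the isomorphism respects the action of $\Gamma_w$ on the stalks at $1$. The Lang map is smooth, so the stalk of $\av_w(A^H_u)$ at $1$ is the intersection cohomology of $\overline{X(u)}$. Since $\sum_ya_y=\res_w(h_x)$, the proposition follows from Theorem \ref{Lusztig}.
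\end{proof}

\begin{lemma}\label{Onto}
The image of $\tau$ spans $\bM\otimes\BQ(v)$.
\end{lemma}

\begin{proof}
It suffices to show that the specialization of $\tau$ at $v=1$ is surjective. There $\bH$ becomes the group algebra of $W$. So $\res_{w'}(T_x)$ becomes the sum of the $u'$ over all pairs $(y,u')\in Y_{w'}\times W_{K_{w'}}$ with $x=y^{-1}w'u'\psi(y)$. Take $x=wu$ with $u\in W_{K_w}$. By Corollary \ref{Triples}, the only nonzero component of $\tau(T_x)$ at $v=1$ is $c_w(T_u)$, at $w$. These functions span $\CC_w$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}

Let $\bN$ be the $\BQ(v)$-vector space with a basis indexed by the pairs $(w,\rho)$. We view an element $n\in\bN$ as a family of virtual characters $n_w$ of the groups $\Gamma_w$, with coefficients in $\BQ(v)$. Its support is the set of $w$ with $n_w\neq0$. The maps $R_w$ embed $\bM\otimes\BQ(v)$ into $\bN$. We denote this embedding by $R$ and its image by $\bN'$. Let $\bN''$ be the sum over $w$ of the orthogonal complements of the spaces $R_w(\CC_w)$, with scalars extended to $\BQ(v)$. Then $\bN=\bN'\oplus\bN''$.

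For an $E$-equivariant complex $C$ on $G$, define $\langle C\rangle\in\bN$ by
$$\langle C\rangle_w:=v^{\ell(w)}\sum_i(-v)^i\,[\CH^i(C)_{\dot w}],$$
and put $b(w,\rho):=v^{-\ell(w)}\langle\IC(w,\rho)\rangle$. The component of $b(w,\rho)$ at $w$ is $\rho$. Its other components vanish outside the closure of $G^w$. They involve only negative powers of $v$, by the support condition for intersection complexes and the formula $\dim G^w=\dim P+\ell(w)$.

Hence the $b(w,\rho)$ form a basis of $\bN$. Let $n\mapsto\bar n$ be the semilinear involution that fixes each of them. Triangularity implies:
\begin{equation}\label{Top}
\text{If $w$ is maximal in the support of $n$, then $(\bar n)_w$ is obtained from $n_w$ by $v\mapsto v^{-1}$.}
\end{equation}

Let $x\in W$. The complex $\av(A_x)[\dim P+\ell(x)]$ is the direct image of a simple pure perverse sheaf under the projection $L/B_L\times G\to G$. By the decomposition theorem and the relative hard Lefschetz theorem,
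$$\av(A_x)\ \cong\ \bigoplus_{w,\rho,m}\IC(w,\rho)\,[\ell(w)-\ell(x)+m]^{\oplus\nu_{w,\rho,m}}\qquad\text{with}\quad\nu_{w,\rho,m}=\nu_{w,\rho,-m}.$$
Together with Proposition \ref{Stalks} this gives
$$R(\tau(C'_x))\ =\ v^{-\ell(x)}\langle\av(A_x)\rangle\ =\ \sum_{w,\rho,m}(-1)^{\ell(w)-\ell(x)}\,\nu_{w,\rho,m}\,(-v)^{-m}\,b(w,\rho).$$
So $R(\tau(C'_x))$ is fixed by the involution. By Lemma \ref{Onto} these elements span $\bN'$. Therefore the involution preserves $\bN'$, and it induces an involution of $\bM\otimes\BQ(v)$ that fixes every $\tau(C'_x)$. This proves the existence in (a), and the uniqueness follows from Lemma \ref{Onto}.

Next let $f\in\CC_w$ and put $n:=\sum_\rho\langle R_w(f),\rho\rangle\,b(w,\rho)$. Write $n=n'+n''$ with $n'\in\bN'$ and $n''\in\bN''$. Since $n_w=R_w(f)$, the components of $n''$ involve only negative powers of $v$. From $\bar n=n$ we get
$$n''-\overline{n''}=\overline{n'}-n'\in\bN'.$$
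Suppose that $n''\neq0$, and let $w'$ be maximal in its support. By \eqref{Top}, the component of $n''-\overline{n''}$ at $w'$ is orthogonal to $R_{w'}(\CC_{w'})$. It also lies in the span of that space, so it is zero. Then $n''_{w'}$ is invariant under $v\mapsto v^{-1}$ and involves only negative powers of $v$. So it vanishes, which is a contradiction.

Thus $n\in\bN'$. Its components are Laurent polynomials, so $n=R(C_{w,f})$ for an element $C_{w,f}\in\bM$ with the properties in (b). The difference of two elements with these properties is fixed by the involution and involves only negative powers of $v$, so it is zero by \eqref{Top}. This proves (b). Finally (c) is the equality $R(C_{w,f})=n$, combined with the fact that $R_w(1)$ is the trivial character. \qed


\section{Consequences and an example}\label{Examples}

\begin{corollary}\label{Betti}
Let $w,w'\in\IW$ and $i\ge0$.
\begin{itemize}
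\item[(a)] The dimension of $\CH^i(\IC(\overline{G^w}))$ along $G^{w'}$ is the value at $q$ of a polynomial that depends only on $(W,S,I,\psi)$, $w$, $w'$ and $i$.
\item[(b)] Whether $\overline{G^w}$ is rationally smooth along $G^{w'}$, and whether it is unibranch there, depends only on $(W,S,I,\psi)$, $w$ and $w'$.
\item[(c)] If $G=\GL_n$ and $\phi$ comes from a split form, then $\CH^i(\IC(\overline{G^w}))=0$ for odd $i$.
\end{itemize}
\end{corollary}

\begin{proof}
By \cite{DL}, Theorem 7.1, the Euler characteristic of $X(u)$ is a polynomial in $q$ that depends only on the Coxeter system, its automorphism and $u$. So (a) follows from Theorem \ref{ThmC}.

For (b), recall that the stalk of $\CH^0$ is the permutation representation on the set of branches. Since $R_{w'}$ is injective, $R_{w'}(f)$ is zero if and only if $f=0$, and it is the trivial character if and only if $f=1$.

In (c), any power of $\phi_{w'}$ that preserves a simple factor of $H_{w'}$ acts trivially on its Dynkin diagram. So the traces that define $c_{w'}(T_u)$ are products of character values of Hecke algebras of type $A$, and these lie in $\mathbb Z[v^2]$. By Proposition \ref{Stalks} the stalks of $\av(A_w)$ lie in even degrees. Now apply Proposition \ref{AreChar} (a).
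\end{proof}

\begin{example}\label{Threefolds}
For principally polarized abelian threefolds, $W$ has generators $a,b,c$, where $ab$, $ac$ and $bc$ have orders $3$, $2$ and $4$. We have $I=J=\{a,b\}$, and $\psi$ interchanges $a$ and $b$. The proper closed strata are indexed by
$$1,\quad c,\quad cb,\quad cba,\quad cbc,\quad cbca,\quad cbcab.$$
Here $1$ is the superspecial locus, and the closures for $cbc$, $cbca$ and $cbcab$ are the loci of $p$-rank $0$, at most $1$ and at most $2$. One finds $K_1=\{a,b\}$, $K_{cba}=\{b\}$ and $K_{cbcab}=\{a\}$, and $K_w=\varnothing$ for the four other elements. The group $\Gamma_1$ is a unitary group in three variables. Let $\theta$ be its cuspidal unipotent character, of degree $p^2-p$. We write $\St$ for the Steinberg characters of $\Gamma_1$ and $\Gamma_{cba}$, of degrees $p^3$ and $p$.

Take $w=cbc$, so that $h_w=1+T_b+T_c+T_{bc}+T_{cb}+T_{cbc}$. Formula \eqref{ResDef} gives
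$$\res_1(h_w)=1+T_b,\qquad\res_c(h_w)=1,\qquad\res_{cb}(h_w)=2,\qquad\res_{cbc}(h_w)=1.$$
The value $2$ comes from $y=1$ and $y=ab$. The curve $\overline{X(b)}$ is a Fermat curve, and $R_1(c_1(1+T_b))=1-v\theta+v^2$. So $\tau(C'_w)$ already satisfies the conditions of Theorem \ref{ThmC} (b), and it equals $C_{w,1}$.

In the other cases one has to subtract lower terms:
\begin{align*}
C_{c,1}&=\tau(C'_c),\qquad\qquad C_{cb,1}=\tau(C'_{cb})-C_{1,1},\\
C_{cba,1}&=(v+v^{-1})^{-1}\tau(C'_{cbab})-(v+v^{-1})\,C_{1,1},\\
C_{cbca,1}&=\tau(C'_{cbca})-C_{cb,1}-C_{1,1},\\
C_{cbcab,1}&=(v+v^{-1})^{-1}\tau(C'_{cbcaba})-C_{cba,1}.
\end{align*}
The table lists $\sum_i[\CH^i(\IC(\overline{G^w}))_{\dot w'}]\,t^i$. An entry is blank when $G^{w'}$ does not lie in the closure.
$$\begin{array}{l|ccccccc}
w\ \backslash\ w' & 1 & c & cb & cba & cbc & cbca & cbcab\\ \hline
c & 1+\St & 1 & & & & & \\
cb & 1+\theta t & 1 & 1 & & & & \\
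cba & 1 & 1 & 1 & 1 & & & \\
cbc & 1+\theta t+t^2 & 1 & 2 & & 1 & & \\
cbca & 1+\theta t+t^2 & 1 & 2 & 1+\St & 1 & 1 & \\
cbcab & 1+t^4 & 1 & 1 & 1 & 1 & 1 & 1
\end{array}$$
The first row shows the $p^3+1$ branches of the one-dimensional closed stratum at a superspecial point. The last row agrees with the description of the non-ordinary locus there as the determinant of a symmetric $3\times3$ matrix.
\end{example}


\section{The wonderful compactification}\label{Compact}

Let $G$ be semisimple and adjoint, and let $\bar G$ be its wonderful compactification \cite{DP}. It is a smooth projective variety, on which we write the action of $G\times G$ as left and right multiplication.

For $J\subset S$ write $Q=P_J=MV$. Choose a cocharacter $\eta$ of $T$ with centralizer $M$ such that $\eta(t)^{-1}z\eta(t)$ tends to $1$ as $t\to0$ for all $z\in V$. Put $\epsilon_J:=\lim_{t\to0}\eta(t)\in\bar G$. This point commutes with $M$ and satisfies $z\epsilon_J=\epsilon_J$ for $z\in V$. The $\epsilon_J$ represent the $G\times G$-orbits of $\bar G$.

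Let $Q^-$ be the parabolic opposite to $Q$, and consider the zip datum $\CZ^J:=(G,Q^-,Q,\mathrm{id}_M)$. It has a frame $(B,T,g)$ with $g$ normalizing $T$ and $gBg^{-1}\cap M=B_M$. After translation by $g^{-1}$, the preceding sections apply to it. The $G$-stable pieces of $\bar G$ are the unions of the conjugacy classes that meet the images of the maps
$$j_{J,w}\colon H_w\to\bar G,\qquad h\mapsto\epsilon_J\,g\dot wh$$
(see \cite{Lu2}, II, Section 12, and \cite{PWZ1}, Section 12).

Let $A$ be a simple perverse sheaf on $\bar G$ that is monodromic for $B\times B$ and equivariant under conjugation by $B$. As $B\times B$ has only finitely many orbits, $A$ is the intersection complex of a local system with finite monodromy on an orbit, so it is pure. Its pullback under $(\gamma,x)\mapsto\gamma^{-1}x\gamma$ descends to $G/B\times\bar G$, and we let $\overline{\av}(A)$ be the direct image on $\bar G$. The \emph{character sheaves on $\bar G$} are the simple perverse sheaves of which some shift is a direct summand of some $\overline{\av}(A)$. By He \cite{He1}, these are the character sheaves defined by Lusztig. In particular they include the intermediate extensions of all character sheaves on $G$.

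\begin{theorem}\label{Wonderful}
Let $C$ be a character sheaf on $\bar G$. For all $J$ and $w$, the complex $j_{J,w}^*C$ is a direct sum of shifts of character sheaves for $(\CZ^J)_w$.
\end{theorem}

\begin{proof}
It suffices to prove this for $\overline{\av}(A)$ in place of $C$. Define $\iota\colon G\to\bar G$ by $\iota(x):=\epsilon_Jx$. For $a\in{}^JW$, let $A^{(a)}$ be the pullback of $A$ to $G$ under $x\mapsto\dot a^{-1}\iota(x)\dot a$. Since $\dot a^{-1}B_M\dot a\subset B$, this complex is equivariant under conjugation by $B_M$ and monodromic for $B_M\times B_M$. So it is admissible for $\CZ^J$.

We claim that $A^{(a)}$ is pure of the same weight as $A$. Let $\BG_m$ act on $\bar G$ by left multiplication through $\eta$. For every $x\in G$ we have $\lim_{t\to0}\eta(t)x=\epsilon_Jx$. So $\epsilon_JG$ lies in the component $F$ of the fixed locus whose attracting set is open and dense. It is a dense orbit in $F$, hence open in $F$. By the Bia{\l}ynicki-Birula decomposition of the smooth variety $\bar G$, all weights on the normal bundle of $F$ are positive. For the inverse action, the attracting set of $F$ is therefore $F$ itself.

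The conjugate of $A$ by $\dot a$ is equivariant under a multiple of $\eta$. So its restriction to $F$ is pure of the same weight, by Theorem \ref{Braden}. The orbit map $\iota\colon G\to\epsilon_JG$ is smooth up to a universal homeomorphism, and the claim follows.

Now decompose $G/B$ into the orbits $Q\dot aB/B$ for $a\in{}^JW$. The map $Q/B_M\to Q\dot aB/B$ is a fibration in affine spaces. The second projection identifies the subgroup $LV$ of the zip group with $Q$, and hence identifies $\CX$ with $Q/B_M$. If $e\in LV$ corresponds to $\gamma\in Q$, the properties of $\epsilon_J$ give
$$\iota(e^{-1}\cdot x)=\gamma^{-1}\iota(x)\gamma .$$
Hence $\iota^*\overline{\av}(A)$ is a successive extension of complexes $\av(A^{(a)})[2m_a](m_a)$ for certain integers $m_a$. By Theorem \ref{Mackey}, the pullbacks of these complexes to $H_w$ are all pure of the same weight, and they are direct sums of shifts of character sheaves for $(\CZ^J)_w$. Lemma \ref{Split} shows that $j_{J,w}^*\overline{\av}(A)$ is their direct sum.
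\end{proof}


\end{document}
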